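\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{Zeta functions of genus 4 curves\\ with completely split jacobian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{teor}{Theorem}[section]
\newtheorem{lem}[teor]{Lemma}
\newtheorem{prop}[teor]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\fq}{\mathbb F_q}
\newcommand{\h}{\mathbb H}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\maketitle

\section*{Introduction}
Which isogeny classes of abelian varieties over a finite field contain a jacobian? Maisner and Nart \cite{mn} answered this for supersingular surfaces in characteristic 2, and Howe, Nart and Ritzenthaler \cite{hnr} for all surfaces. In dimension 3, treated in \cite{nr} for the supersingular classes in characteristic 2, jacobians are still dense in the moduli space. In dimension 4 they lie on a hypersurface, and the problem changes its nature. Over $\overline\Q$ some fourfolds are isogenous to no jacobian \cite{co}, \cite{ts}. Over $\overline\F_p$, Shankar and Tsimerman \cite{st} conjecture that every fourfold is isogenous to one. They prove this, allowing stable curves, on the Newton strata of codimension at least two, where isogeny classes contain complete curves. Ordinary isogeny classes are discrete. For them the evidence in \cite{st} is a counting heuristic, together with a specially built hypersurface of $X(1)^{270}$ that meets every class.

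This paper establishes the predicted behaviour for almost all completely split classes, with smooth curves and without extending the ground field (Theorem \ref{main}):

\begin{quote}\it
As the characteristic of $\fq$ tends to infinity, for a proportion tending to $1$ of the quadruples of integers with $|a_i|\le2\sqrt q$, the polynomial $\prod_{i=1}^4(1-a_iT+qT^2)$ is the numerator of the zeta function of a curve of genus $4$ over $\fq$.
\end{quote}

Constructions of genus 4 curves with decomposable jacobian, and searches for them in a given class, can be found in \cite{ho}, \cite{knrr}, \cite{bk}. The conjecture itself is not proved here: simple fourfolds and small characteristics are not covered.

In section \ref{three} we construct threefolds of curves whose jacobians are products of four elliptic curves up to isogeny. The variance of the number of their points in an isogeny class lies exactly at the limit of what the Lang--Weil estimates can see. We pass this limit by averaging over Hecke correspondences, whose intersections are studied in section \ref{hecke}, and by a bilinear estimate proved in section \ref{count}. The geometry rests on theorems of Marcucci--Naranjo \cite{mar} and Barth \cite{ba}. The way we obtain square root cancellation from a moment is due to Larsen and Xu \cite{xu}. The use of an amalgam in Proposition \ref{bert} follows Ihara and Serre (cf.\ \cite{th}).

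\section{Modular curves and bielliptic curves of genus 4}\label{prel}
This section fixes notation and collects the results that we quote. Let $\h_g$ be the Siegel half space and $\h=\h_1$. For $N\ge3$ put $\Gamma=\Gamma(N)$ and $Y=Y(N)=\Gamma\backslash\h$. This curve classifies elliptic curves with a basis of the $N$-torsion whose Weil pairing is a fixed primitive root of unity $\zeta$.

The letters $\ell,\ell'$ denote primes $\equiv1\pmod N$. The Hecke correspondence $T_\ell$ has two finite \'etale projections $p_1,p_2$ to $Y$, and it is symmetric. On $Y^k$ we write $T_\ell$ for its $k$-th cartesian power. Its {\it branches} are the $k$-tuples of matrices $\ell^{-1/2}M$, with $M$ integral, $\det M=\ell$ and $M\equiv1\pmod N$. Let $\Gamma'$ be the conjugate of $\Gamma$ by $\diag(1,\ell)$, so that $T_\ell=(\Gamma\cap\Gamma')\backslash\h$ for $k=1$.

\begin{itemize}
\item[(H1)] Any non-empty open subset of $\SL_2(\R)^k$ contains a branch of $T_\ell$ for all large $\ell$ \cite{cou}.
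\item[(H2)] The amalgam $\Gamma*_{\Gamma\cap\Gamma'}\Gamma'$ is the principal congruence subgroup of level $N$ of $\SL_2(\Z[1/\ell])$ \cite[II.1.4]{se1}. Each of its subgroups of finite index contains some $\Gamma(N')$ \cite{se2}.
\item[(H3)] If $B_1,B_2\subseteq Y^k$ are closed and $p_1^{-1}B_1=p_2^{-1}B_2$, then $B_1=\emptyset$ or $B_1=Y^k$.
\end{itemize}
The last fact holds because the group in (H2) is dense in $\SL_2(\R)$. We call a variety over $Y^k$ {\it full} if its pullback to $Y(N')^k$ is irreducible for every multiple $N'$ of $N$.

Let $C$ be a complex curve of genus 4 with an involution $\sigma$ whose quotient has genus 1. These pairs form an irreducible moduli space $\mathcal R_{1,6}$. In the unimodular lattice $\Lambda=H_1(C,\Z)$, the eigenlattices $\Lambda^+$, $\Lambda^-$ of $\sigma$ have types $(2)$ and $(1,1,2)$. The automorphisms of $(\Lambda,\sigma)$ that are trivial on $\Lambda^-$ form the group $\Gamma(2)\subset\SL(\Lambda^+)$.

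\medskip
\noindent{\bf Theorem (Marcucci--Naranjo \cite{mar}).} {\it The Prym map from $\mathcal R_{1,6}$ to the moduli space of $(1,1,2)$-polarized abelian threefolds is birational.}
\medskip

Let $\mathcal T$ be the manifold of pairs $(C,\sigma)$ marked by $(\Lambda,\sigma)$, with period map $\mathcal T\to\h\times\h_3$. By the theorem, $\mathcal T$ is a covering with group $\Gamma(2)$ over an open set $\Omega\subseteq\h_3$, which is the inverse image of the complement of an algebraic hypersurface. The Legendre invariant of $C/\sigma$ descends to a holomorphic function $\lambda$ on $\Omega$.

We also use Barth's pencil \cite{ba} (see also \cite{ik}). On a general $(1,2)$-polarized abelian surface $S$, the polarization is given by a pencil of symmetric genus 3 curves, with four base points fixed by $-1$. The quotients by $-1$ form an elliptic fibration whose singular fibres are twelve fibres of type $I_2$. The Prym variety of each smooth member maps isogenously onto $S$.

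Now let $q$ be a power of a prime $p\nmid 2N$, and fix a reduction of $\zeta$. For $\gamma\in\GL_2(\Z/N)$ of determinant $q$ there is a twist $Y_\gamma$ of $Y$ over $\fq$. Its rational points are the elliptic curves over $\fq$ with a basis as above on which Frobenius acts by $\gamma$. For $\ell\ne p$, the correspondence $T_\ell$ is defined over $\fq$ on $Y_\gamma$, and its rational points join curves with the same trace.

Sections \ref{three} and \ref{hecke} take place over $\C$, with varieties defined over number fields. The conclusions that we use concern dimensions, cardinalities and irreducible components of fibres. They therefore hold over $\overline\Q$, and over $\overline\F_p$ for large $p$. Dense open subsets of powers of $Y$ are always chosen as inverse images under $j$ of open sets defined over $\Q$, so they make sense on every twist.

Finally, suppose that $V/\fq$ is geometrically a fibre, of dimension at most $n$, of a fixed morphism of schemes of finite type over $\Z$. Then
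\begin{equation}\label{lw}
|V(\fq)|=c(V)q^n+O(q^{n-1/2}),
\end{equation}
where $c(V)$ is the number of $n$-dimensional geometric components fixed by Frobenius. By \cite{de} the constant is bounded by a sum of Betti numbers, so it depends only on the morphism.

\section{Construction of the threefold $D$}\label{three}
For $g\in\Sp_6(\R)$ let $\iota_g(z_1,z_2,s)=g\cdot\diag(z_1,z_2,s)$, an embedding of $\h^3$ in $\h_3$. For a function $G(z_1,z_2,s)$ we denote partial derivatives by subscripts and put
$$
J(G)=G_1G_2G_s\,(G_1G_{2s}-G_2G_{1s}).
$$
We say that $g$ is {\it good} if
\begin{itemize}
\item[(a)] $J(\lambda\circ\iota_g)$ is non-zero at some point;
\item[(b)] for some $(z_1,z_2)$, the covering $\mathcal T$ is non-empty and connected over $\iota_g(z_1,z_2,\h)\cap\Omega$.
\end{itemize}
As $\Gamma(2)$ is finitely generated, the condition in (b) is open in $(g,z_1,z_2)$. Thus goodness is an open condition. It depends only on the orthogonal decomposition of $\Lambda^-\otimes\R$ into three planes defined by $g$.

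\subsection*{Existence of good decompositions}

\begin{lem}\label{local}
In suitable real symplectic coordinates there is a non-empty open set $O$ of block diagonal matrices in $\h_1\times\h_2\subset\h_3$ with the following property. For every connected neighbourhood $\mathcal N\subseteq\h_3$ of a point of $O$, the monodromy group of $\mathcal T$ over $\mathcal N\cap\Omega$ is $\Gamma(2)$.
\end{lem}

\begin{proof}
Along the smooth part of Barth's pencil, the anti-invariant rational homology is the constant Hodge structure $H_1(S,\Q)$. Hence the monodromy group $M$ on the invariant part lies in $\Gamma(2)$.

The Legendre invariant is a finite map $\mathbb P^1\to\mathbb P^1$. It is unramified over $0,1,\infty$, because the singular fibres have type $I_2$. It therefore factors through no non-trivial covering of $\mathbb P^1-\{0,1,\infty\}$, so that $\pm M=\Gamma(2)$. Moreover, $M$ contains the square of a primitive transvection at each of the three classes of cusps, and by conjugation it contains all such squares. Since
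$$
\begin{pmatrix}1&2\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-2&1\end{pmatrix}=-\begin{pmatrix}2&-1\\1&0\end{pmatrix}^2,
$$
we get $-1\in M$ and $M=\Gamma(2)$.

Choose finitely many based loops in the pencil whose monodromies $\gamma_j$ generate $\Gamma(2)$. To each curve of these loops attach a fixed elliptic curve $E'$, by its origin, at a fixed base point of the pencil. Smooth the node by $xy=\eps$, using local coordinates that are odd under $-1$ and vary continuously along the loops. The involution extends with six fixed points, so we obtain loops in $\mathcal R_{1,6}$. They lift to paths in $\mathcal T$ from a point $\xi$ to the points $\gamma_j\xi$.

As $\eps\to0$, the images of these paths in $\h_3$ converge uniformly to the period matrix $o$ of the product of $E'$ with the constant Prym surface. A small deformation moves the paths off the inverse image of $\h_3-\Omega$, a nowhere dense analytic set. So $o$ has the required property. When $E'$ and $S$ vary, $o$ fills an open subset of $\h_1\times\h_2$.
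\end{proof}

\begin{lem}\label{good}
Good decompositions exist.
\end{lem}

\begin{proof}
The matrices $o+vv^t$, with $o\in O$ and $v\in\C^3$ small, cover an open subset of $\h_3$. Hence some line $o+\C vv^t$ meets $\Omega$. By Weierstrass preparation there is a polydisc $\mathcal N=\mathcal N'\times\Delta$ around $o$, with $\Delta$ in the direction $vv^t$, in which $\mathcal N-\Omega$ is finite over $\mathcal N'$ and stays away from the boundary of $\Delta$.

Outside a discriminant, $\mathcal N\cap\Omega\to\mathcal N'$ is a fibre bundle. It has a constant section near the boundary of $\Delta$, and this section extends over the contractible space $\mathcal N'$. So the fundamental group of a general fibre surjects onto $\pi_1(\mathcal N\cap\Omega)$. By Lemma \ref{local}, $\mathcal T$ is connected over this fibre.

The group $\Sp_6(\R)$ is transitive on pairs formed by a point of $\h_3$ and a line of rank one direction through it. Thus the line containing our fibre meets $\h_3$ in $\iota_{g_0}(i,i,\h)$ for some $g_0$, and (b) holds near $g_0$.

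Fix $\tau^0=\diag(i,i,s_0)$ with $g_0\tau^0\in\Omega$. The value of $J(\lambda\circ\iota_g)$ at $(i,i,s_0)$ is holomorphic on the connected set $\{g\in\Sp_6(\C):g\tau^0\in\Omega\}$. If it does not vanish identically, it is non-zero for real $g$ arbitrarily near $g_0$, and we are done.

The function $\lambda$ is not constant, since $\Gamma(2)$ fixes no point of $\h$. Take $\tau_1\in\Omega$ with $d\lambda(\tau_1)\ne0$, and consider the complex symplectic transformations
$$
\tau^0+x\longmapsto\tau_1+a\,x(1+cx)^{-1}a^t,\qquad a\in\GL_3(\C),\ c=c^t.
$$
For $x=\diag(x_1,x_2,x_3)$, the pullback of $\lambda$ is, to second order,
$$
\lambda(\tau_1)+\sum_i\theta_{ii}x_i+Q(x)-\sum_{i,j}\theta_{ij}c_{ij}x_ix_j.
$$
Here $\theta=a^t\theta_0a$, where $\theta_0\ne0$ is the symmetric matrix representing $d\lambda$, and the quadratic form $Q$ is independent of $c$. For general $a$ no entry of $\theta$ vanishes. The first derivatives are then non-zero, and the mixed second derivatives can be prescribed by choosing $c$. Hence $J\ne0$ for some $c$.
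\end{proof}

\subsection*{Choice of the gluing}

\begin{lem}\label{planes}
Let $d_1$ be a sufficiently large prime, and $d_2$ a prime sufficiently large in terms of $d_1$. There is a good decomposition spanned by primitive sublattices $\Pi_1,\Pi_2,\Pi_4$ of $\Lambda^-$, with $\Pi_1,\Pi_2$ of types $(d_1),(d_2)$.
\end{lem}

\begin{proof}
Let $L$ be a lattice of rank at least 4 with a non-degenerate integral alternating form that takes the value 1. We claim that any non-degenerate real plane $\Pi$ is approximated by primitive sublattices of type $(d)$, as the prime $d$ tends to infinity.

The vectors $a$ with $\langle a,L\rangle=\Z$ have dense directions, as one sees by applying powers of transvections to one of them. Fix such an $a$ with direction close to $\Pi$, and a real $b_0$ with $\langle a,b_0\rangle=1$, so that $a,b_0$ span a plane close to $\Pi$. Take $b\in L$ with $\langle a,b\rangle=d$ at bounded distance from $db_0$. Adding to $b$, if necessary, a fixed vector orthogonal to $a$, we make $a,b$ independent modulo $d$. They then span a primitive sublattice, which proves the claim.

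Apply the claim first to $\Lambda^-$, and then to the orthogonal complement of $\Pi_1$ in $\Lambda^-$, which has type $(1,2d_1)$. Lemma \ref{good} and the openness of goodness finish the proof.
\end{proof}

Fix such odd primes $d_1<d_2$, and put $\Pi_3=\Lambda^+$, $d_3=2$, $N=d_4=2d_1d_2$. Since $d_1,d_2,d_3$ are distinct, $\Pi_1\oplus\Pi_2\oplus\Pi_3$ is primitive in $\Lambda$. Hence $\Pi_4$ has type $(d_4)$, and $\Lambda/\bigoplus\Pi_i$ is the sum, for $i\le3$, of the graphs of isomorphisms $d_i^{-1}\Pi_i/\Pi_i\to d_i^{-1}\Pi_4/\Pi_4$. Let $\mu_i\in\GL_2(\Z/d_i)$ be their matrices in oriented bases.

Given a point of $Y^4$, divide $E_1\times\dots\times E_4$ by the graphs of the three maps $\mu_i\colon E_i[d_i]\to E_4[d_i]$. The product polarization with multiplicities $d_1,\dots,d_4$ descends to a principal one. This defines a morphism from $Y^4$ to the moduli stack $\mathcal A_4$, over $\Z[1/N,\zeta]$. The fibre product
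$$
Y^4\times_{\mathcal A_4}\mathcal M_4
$$
is a scheme, quasi-finite over $Y^4$. It classifies smooth curves together with an isomorphism of their polarized jacobian with this quotient.

Let $D$ be its reduced part over a small dense open subset of the product $Y^3$ of the factors $1,2,4$. We shall shrink this open set freely. Write $Y^4=X\times W$, where $X$ comprises the first two factors and $W$ the last two, and let $D_x$ be the fibre over $x\in X$. We use $z_1,z_2,t,s\in\h$ as coordinates on the four factors.

\begin{prop}\label{D}
$D$ is an irreducible threefold, quasi-finite over $\mathcal M_4$. Moreover,
\begin{enumerate}
\item near some point, $D$ is a graph $t=G(z_1,z_2,s)$ with $J(G)\ne0$;
\item for each multiple $N'$ of $N$ and general $x$, the pullback of the curve $D_x\to W$ to $Y(N')^2$ is irreducible.
\end{enumerate}
\end{prop}

\begin{proof}
If a curve has one of our fourfolds as its jacobian, then $\sigma$ or $-\sigma$ comes from the curve, by Torelli's theorem. It cannot be $-\sigma$, since a curve of genus 4 has no quotient of genus 3. So $D$ is an open part of the quotient by $\Gamma^4$ of the pullback of $\mathcal T$ to $\iota_g^{-1}(\Omega)$, and it is a finite covering of an open subset of $Y^3$.

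Now (a) gives 1, because $\lambda$ is a local coordinate on $\h$. Condition (b) gives 2 for $x$ in an open set of the usual topology, hence for general $x$ by constructibility. Taking $N'=N$ shows that $D$ is irreducible. The fibres over $\mathcal M_4$ are algebraic and countable, hence finite.
\end{proof}

\section{Intersections of Hecke translates}\label{hecke}
Only Proposition \ref{D} is used in this section. Shrink $D$ so that it is smooth over $X$ and over $W$, and all non-empty $D_x$ are irreducible. Let $D_2\subseteq D\times_XD$ be the open set where the map to $W^2$ is \'etale. In the chart of Proposition \ref{D}, the jacobian determinant of this map is, up to sign,
$$
G_1(z,s)G_2(z,\tilde s)-G_2(z,s)G_1(z,\tilde s),\qquad z=(z_1,z_2).
$$
Since $J(G)\ne0$, two distinct nearby points of a fibre in this chart form a point of $D_2$.

\begin{lem}\label{c}
$D$ is full over $W$, and $D_2$ is full over $W^2$. After shrinking $D$, there is an integer $c$ such that:
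\begin{enumerate}
\item for each $P\in D_x$, all but at most $c$ points $\tilde P\in D_x$ satisfy $(P,\tilde P)\in D_2$;
\item for each $x$, the set $D_x\times_WD_{x'}$ is finite for all but at most $c$ points $x'$.
\end{enumerate}
\end{lem}

\begin{proof}
The pullbacks of $D$ and $D_2$ to any level are smooth over $X$ with irreducible general fibre, so they are irreducible. The complement of $D_2$ in $D\times_XD$ has dimension at most 3, which gives 1 over a dense open subset of $D$.

If $D_x\times_WD_{x'}$ is infinite, the two curves have images with the same closure in $W$. Given finitely many such $x'$, a general pair of points of this closure lifts to $D_2$ over each of them. So their number is bounded by the degree of $D_2\to W^2$.
\end{proof}

\begin{prop}\label{bert}
Let $A,B$ be irreducible varieties, smooth over $Y^k$, with $A$ full. Then $A\times_{Y^k}T_\ell\times_{Y^k}B$ is irreducible for all large $\ell$.
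\end{prop}

\begin{proof}
Over a dense open set $\mathcal U\subseteq Y^k$, the components of the fibres of $A$ and of $B$ form connected finite coverings. Let $S_A,S_B$ be their fibres and $\Phi_A,\Phi_B$ their monodromy groups. The fibre product is smooth over $T_\ell$, so its components are the orbits on $S_A\times S_B$ of the group $\pi=\pi_1(p_1^{-1}\mathcal U\cap p_2^{-1}\mathcal U)$.

For large $\ell$, the group $\SL_2(\F_\ell)^k$ has no non-trivial quotient in common with $\Phi_A$ or $\Phi_B$. Hence $\pi$ surjects onto each of them. By Goursat's lemma its image is $\Phi_A\times_\Phi\Phi_B$, for a common quotient $\Phi$. We obtain two $\Phi$-coverings of $\mathcal U$ whose pullbacks by $p_1$ and $p_2$ agree.

As $p_1,p_2$ are \'etale, (H3) shows that the branch divisors of these coverings in $Y^k$ are empty. By purity they are given by homomorphisms $\Gamma^k\to\Phi$ and $\Gamma'^k\to\Phi$, which agree on the intersection of the two groups. Applying (H2) to each factor, we see that the first one is trivial on some $\Gamma(N')^k$.

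Since $A$ is full, the kernel of $\Phi_A\to\Phi$ is therefore transitive on $S_A$. It follows that $\Phi_A\times_\Phi\Phi_B$ is transitive on $S_A\times S_B$.
\end{proof}

For $\ell\ne\ell'$ consider the smooth fourfold
$$
Z=D\times_WT_\ell\times_WT_{\ell'}\times_WD.
$$
A point of $Z$ has two ends $P,P'\in D$, lying over $x=(z_1,z_2)$ and $x'=(z_1',z_2')$. We regroup these coordinates as
$$
u=(z_1,z_1')\in U=Y^2,\qquad v=(z_2,z_2')\in V=Y^2,
$$
so that $X\times X=U\times V$. Let $Z_u\to V$ be the fibre over $u$.

\begin{prop}\label{indep}
Fix $\ell'$, let $\ell$ be sufficiently large, and restrict $D$ to any sufficiently small dense open subset of $X$. Then $Z\to U\times V$ is quasi-finite, and there are a dense open set $U^\circ\subseteq U$ and an integer $c'$ with the following property.

Let $1\le r\le4$ and $u_2,\dots,u_r\in U^\circ$. For all but at most $c'$ points $u_1\in U^\circ$, the projection
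$$
Z_{u_1}\times_VZ_{u_2}\times_V\dots\times_VZ_{u_r}\longrightarrow Z_{u_2}\times_V\dots\times_VZ_{u_r}
$$
induces a bijection between two-dimensional components (the empty product is $V$). The same holds with $U$ and $V$ interchanged.
\end{prop}

\begin{proof}
By Proposition \ref{bert} and Lemma \ref{c}, $Z$ is irreducible. Locally, $Z$ consists of the pairs $P,P'$ whose images in $\h^2$ differ by an element $g\in\SL_2(\R)^2$, the product of a branch of $T_{\ell'}$ and a branch of $T_\ell$. By (H1), for large $\ell$ these elements meet each of finitely many prescribed open sets.

\medskip
{\it Step 1: finiteness.} Let $B_1\subset W$ be the closure of the image of $D_x$, and $B_2$ the image under $T_{\ell'}$ of the corresponding curve for $D_{x'}$. For $x,x'$ in a small dense open set, $p_1^{-1}B_1$ and $p_2^{-1}B_2$ are irreducible curves in $T_\ell$, by Proposition \ref{D}. They are distinct by (H3). So $Z\to X\times X$ is quasi-finite, and hence dominant.

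\medskip
{\it Step 2: a connected graph.} Let $F$ be a general fibre of $Z\to X\times X$, and $\mathfrak G$ the monodromy group, which is transitive on $F$. Call two points of $F$, with ends $P,P'$ and $\tilde P,\tilde P'$, {\it adjacent} if both $(P,\tilde P)$ and $(P',\tilde P')$ lie in $D_2$. The adjacent pairs of all fibres form the variety
$$
D_2\times_{W^2}T_\ell\times_{W^2}T_{\ell'}\times_{W^2}D_2,
$$
which is irreducible by Proposition \ref{bert}. So $\mathfrak G$ is transitive on adjacent pairs.

Let $k,k'$ be the numbers of values taken by $P,P'$ on $F$. We claim that $k,k'>4c$. Take $4c+1$ distinct points of one curve $D_x$ in our chart. For each of them choose $g\in\SL_2(\R)^2$ that fixes its image in $\h^2$ and rotates just one factor. As $G_s\ne0$, the curve and its translate by $g$ cross transversally there. These crossings persist when the $g$ are replaced by nearby products of branches, and $(x,x)$ by a nearby general point $(x,x')$. This proves the claim.

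By transitivity, each value of $P$ is taken $|F|/k$ times, and each value of $P'$ is taken $|F|/k'$ times. By Lemma \ref{c}, a point of $F$ fails to be adjacent to at most $c|F|/k+c|F|/k'<|F|/2$ points. Hence the adjacency graph is connected.

\medskip
{\it Step 3: a moving branch divisor.} Since $J(G)\ne0$, the functions $s$, $t$, $m=G_s$ are coordinates on $D$ near a point $P_0$. An element $g=(g_3,g_4)\in\SL_2(\C)^2$ near the identity acts locally by
$$
g(s,t,m)=\bigl(g_4(s),\ g_3(t),\ m\,g_3'(t)/g_4'(s)\bigr).
$$
If $g$ is a product of branches, an open piece of $Z$ is given by
$$
\Psi(z,z',s):=g_3(G(z,s))-G(z',g_4(s))=0.
$$
The critical locus $\Psi_s=0$ of its projection to $X\times X$ is the set of pairs $(P,gP)$. For $i=1,2$ put $\rho_i(P)=g_3'(t)G_i(P)/G_i(gP)$. We want the following conditions to hold at $P=P_0$:
\begin{equation}\label{fold}
\Psi_{ss}\ne0,\qquad dz_i(P)\wedge dz_i(gP)\wedge d\rho_i(P)\ne0\quad(i=1,2).
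\end{equation}
They are open conditions, expressed by holomorphic functions of $g$. If they hold for one complex $g$ near the identity, they hold for an open set of real $g$, and so for a product of branches.

Centre $s,t$ at $P_0$ and take $g_3(t)=t/(1-\alpha t)$, $g_4(s)=s/(1-\beta s)$, with $\alpha,\beta$ small and non-zero, and $\beta\ne\alpha m$. Then $gP_0=P_0$ and $\Psi_{ss}=2m(\alpha m-\beta)\ne0$. With $\vartheta=2m(\alpha\,dt-\beta\,ds)$, we have at $P_0$
$$
dz_i(gP)=dz_i+\frac{\partial z_i}{\partial m}\,\vartheta,\qquad
d\log\rho_i=2\alpha\,dt-\frac{\partial\log G_i}{\partial m}\,\vartheta .
$$
The two numbers $\partial z_i/\partial m$ are not both zero, and $\sum_iG_i\,\partial z_i/\partial m=0$. So neither is zero. The three differentials thus span the same space as $dz_i,ds,dt$, which are independent. This proves (\ref{fold}).

As $\Psi_{ss}\ne0$, our piece of $Z$ is a double cover, branched along a smooth hypersurface germ of $X\times X$ with conormal form
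$$
\sum_i\bigl(g_3'(t)G_i(P)\,dz_i-G_i(gP)\,dz_i'\bigr).
$$
The two points exchanged around this germ have distinct nearby values of $s$, so they are adjacent. Let $\Sigma\subset U\times V$ be the irreducible hypersurface containing the germ. The slope of the curve $\Sigma_u\subset V$ is $\rho_2$. By (\ref{fold}), $\Sigma$ dominates $U$, and the map
\begin{equation}\label{gauss}
(u,v)\longmapsto(v,\mbox{ tangent line to $\Sigma_u$ at }v)
\end{equation}
is defined and quasi-finite on a dense open set $\Sigma^\circ\subseteq\Sigma$.

\medskip
{\it Step 4: conclusion.} Let $\mathfrak B\supseteq\Sigma$ be a hypersurface outside which $Z\to U\times V$ is a finite covering. Choose $U^\circ$ so that $\Sigma^\circ_u$ is dense in the curve $\Sigma_u$ for $u\in U^\circ$, and the triples $(V,\mathfrak B_u,\Sigma_u)$ form a topologically locally trivial family \cite{ve}.

The loops in $V-\mathfrak B_u$ around the components of $\Sigma_u$ generate a subgroup $\mathfrak N$ of $\mathfrak G$, which is normal by local triviality. By Step 3, some adjacent pair lies in one $\mathfrak N$-orbit. By Step 2 all adjacent pairs do, and $\mathfrak N$ is transitive on $F$.

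Suppose that no component of $\Sigma_{u_1}$ lies in $\mathfrak B_{u_2}\cup\dots\cup\mathfrak B_{u_r}$. Then the loops around $\Sigma_{u_1}$ act trivially on the fibres of $Z_{u_2},\dots,Z_{u_r}$, and they generate a transitive group on the fibre of $Z_{u_1}$. This gives the required bijection.

The curves $\mathfrak B_{u_j}$ have a bounded number of components. A given irreducible curve lies in $\Sigma_{u}$ for only a bounded number of $u\in U^\circ$, because at a general point $v$ of the curve all these $(u,v)$ have the same image under (\ref{gauss}). This bounds the number of exceptional $u_1$. For the last assertion use $\rho_1$ in place of $\rho_2$.
\end{proof}

\section{Distribution of the rational points of $D$}\label{count}
Call $(\gamma_1,\dots,\gamma_4)\in\GL_2(\Z/N)^4$ {\it admissible} if all determinants are $q$ and $\mu_i\gamma_i\equiv\gamma_4\mu_i\pmod{d_i}$ for $i\le3$. The three graphs are then stable under Frobenius, and $\prod Y_{\gamma_i}\to\mathcal A_4$ is defined over $\fq$. So $X,W,D,Z,U,V$ acquire models over $\fq$, which we denote by the same letters.

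By the definition of $D$ as a fibre product of stacks, a point of $D(\fq)$ gives a genus 4 curve over $\fq$ whose jacobian is $\fq$-isogenous to $E_1\times\dots\times E_4$. In particular no quadratic twist intervenes. From now on $p$ is large, and the estimates are uniform in $q$ and in the $\gamma_i$.

\subsection*{A bilinear estimate}

\begin{prop}\label{bil}
Let $Z$ be as in Proposition \ref{indep}, and let $K(u,v)$ be the number of its rational points over $(u,v)$. For any subsets $R\subseteq U(\fq)$, $R'\subseteq V(\fq)$ with $O(q^{3/2})$ elements,
$$
\sum_{u\in R,\,v\in R'}K(u,v)=|R||R'|+O(q^{23/8}).
$$
\end{prop}

\begin{proof}
The function $K$ is bounded, and $U-U^\circ$, $V-V^\circ$ have $O(q)$ rational points. At a cost of $O(q^{5/2})$ we may assume $R\subseteq U^\circ$ and $R'\subseteq V^\circ$. Over any finite extension $\F_Q$ of $\fq$ put $\kappa=K-1$ and
$$
S(\mathbf v)=\sum_{u\in U^\circ(\F_Q)}\ \prod_{j=1}^4\kappa(u,v_j),\qquad\mathbf v\in V^\circ(\F_Q)^4 .
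$$
The bijections of Proposition \ref{indep} commute with Frobenius. Expanding the products and applying (\ref{lw}), we find:
\begin{itemize}
\item[(i)] for each $u'$, and all but $O(1)$ points $u$, $\sum_v\kappa(u,v)\kappa(u',v)=O(Q^{3/2})$;
\item[(ii)] for each $v_2,v_3,v_4$, and all but $O(1)$ points $v_1$, $S(\mathbf v)=O(Q^{3/2})$.
\end{itemize}
From (i),
\begin{equation}\label{moment}
\sum_{\mathbf v}S(\mathbf v)^2=\sum_{u,u'}\Bigl(\sum_v\kappa(u,v)\kappa(u',v)\Bigr)^4\ll Q^2Q^8+Q^4Q^6\ll Q^{10}.
\end{equation}

We now argue as in \cite{xu}. The function $S$ is an alternating sum of point counts on the fibres of sixteen fixed morphisms to $(V^\circ)^4$. So it is the trace function of an alternating sum of their $2$-adic direct images with compact support. These sheaves have bounded rank, and they are lisse on a dense open set $\mathcal V$ that can be chosen in characteristic zero. Their irreducible constituents over $\fq$ are pure of integral weight \cite[3.3.1, 3.4.1]{de}.

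Let $w$ be the largest weight of a constituent with non-zero net multiplicity, if there is one. By the trace formula and Schur's lemma, the Ces\`aro mean over $Q=q^n$ of
$$
Q^{-8-w}\sum_{\mathbf v\in\mathcal V(\F_Q)}S(\mathbf v)^2
$$
is the sum of the squares of the net multiplicities in weight $w$, which is at least 1. By (\ref{moment}) we get $w\le2$. Hence $S(\mathbf v)=O(q)$ on $\mathcal V(\fq)$.

A fixed proper closed subset of $V^k$ contains $O(q^{1+3(k-1)/2})$ points of $R'^k$. This follows by induction on $k$, since each of its fibres over $V^{k-1}$ is either $V$ or has $O(q)$ rational points. So $O(q^{11/2})$ points of $R'^4$ lie outside $\mathcal V$. Only $O(q^{9/2})$ points of $R'^4$ are exceptional in (ii), and for these $S=O(q^2)$. Therefore
$$
\sum_{u\in U^\circ(\fq)}\Bigl(\sum_{v\in R'}\kappa(u,v)\Bigr)^4=\sum_{\mathbf v\in R'^4}S(\mathbf v)\ll q^6q+q^{11/2}q^{3/2}+q^{9/2}q^2\ll q^7 .
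$$
By H\"older's inequality, $\sum_{R\times R'}\kappa\ll(|R|^3q^7)^{1/4}\ll q^{23/8}$.
\end{proof}

\subsection*{The second moment}
Let $L$ be a finite set of primes $\equiv1\pmod N$. We say that a point $(x,y)\in X(\fq)\times W(\fq)$ is {\it reached} if $D$ has a rational point over some $(x',y')$ such that $x'$ has the same pair of traces as $x$, and $y'$ is joined to $y$ by a rational point of $T_\ell$ for some $\ell\in L$.

\begin{prop}\label{reach}
For every $\eps>0$ there is a set $L$ such that, for large $p$, all but at most $\eps q^4$ points are reached.
\end{prop}

\begin{proof}
Let $\delta>0$ be small. Choose $M$ primes, each sufficiently large in terms of the previous ones, so that Proposition \ref{indep} applies to every pair. They form the set $L$. Put $\eta=\sum_{\ell\in L}1/\ell$, which can be made as small as we wish. Shrink $D$ over $X$ as Proposition \ref{indep} requires, and so that the non-empty curves $D_x\times_WT_\ell$ are irreducible for $\ell\in L$.

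Below, the constants in $O(\cdot)$ depend only on $D$ as it stood in Lemma \ref{c}. The terms $o(\cdot)$ refer to $p\to\infty$, with $\delta$ and $L$ fixed.

Put $b=\lfloor\delta\sqrt q\rfloor$. For $i=1,2$, cut the set of points of $Y_{\gamma_i}(\fq)$ with a given trace into {\it blocks} of $b$ points, discarding fewer than $b$. There are at most $4\sqrt q+1$ traces. A {\it box} $I\subseteq X(\fq)$ is a product of two blocks, and the number $B$ of boxes satisfies
$$
Bb^2=(1+O(\delta)+o(1))q^2.
$$
Let $n_I(y)$ be the number of rational points of $D$ over $I\times\{y\}$. Let $T_\ell$ act on functions on $W(\fq)$ by summation over its rational points, and put $f_I=\sum_{\ell\in L}T_\ell n_I$. If $f_I(y)>0$, all points of $I\times\{y\}$ are reached.

By part 2 of Lemma \ref{c},
\begin{equation}\label{diag}
\sum_{I,y}n_I(y)^2=O(Bb^4+Bb^2q)=O(q^3).
\end{equation}
Let $R$ and $R'$ be the sets of pairs in a common block of $Y_{\gamma_1}$ and of $Y_{\gamma_2}$. For $\ell\ne\ell'$ in $L$, Proposition \ref{bil} gives
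\begin{equation}\label{off}
\sum_{I,y}T_\ell n_I(y)\,T_{\ell'}n_I(y)=\sum_{R\times R'}K(u,v)=Bb^4+o(q^3).
\end{equation}

Let $W'\subseteq W(\fq)$ be the set of points whose two traces $a$ both satisfy $\ell\nmid a^2-4q$ for all $\ell\in L$. The geometric monodromy of the $\ell$-torsion over $Y$ is $\SL_2(\F_\ell)$, so the complement of $W'$ has $O(\eta q^2)+o(q^2)$ points by Chebotarev's theorem. The set $W'$ is stable under $T_\ell$, and each of its points has at most four rational neighbours. Hence $\sum_{W'}(T_\ell n_I)^2\le16\sum n_I^2$. With (\ref{diag}) and (\ref{off}) this yields
\begin{equation}\label{second}
\sum_I\sum_{y\in W'}f_I(y)^2\le M^2Bb^4\bigl(1+O(M^{-1}\delta^{-2})+o(1)\bigr).
\end{equation}

Applying (\ref{lw}) to the curves $D_x\times_WT_\ell$ gives $\sum_{I,y}T_\ell n_I(y)=Bb^2q+o(q^3)$. To restrict this sum to $W'$, note that $\sum_In_I(y)=O(q)$ for each $y$. Also $\sum_y(T_\ell1)(y)^2\le(4+o(1))q^2$, since $T_\ell\times_WT_\ell$ has four geometric components. By the Cauchy--Schwarz inequality, the points outside $W'$ contribute $O(\sqrt\eta\,q^3)+o(q^3)$. Thus
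\begin{equation}\label{first}
\sum_I\sum_{y\in W'}f_I(y)=MBb^2q\bigl(1+O(\sqrt\eta)+o(1)\bigr).
\end{equation}

The number of pairs $(I,y)$ with $f_I(y)>0$ is at least the square of (\ref{first}) divided by (\ref{second}). Each pair accounts for $b^2$ points, so at least
$$
q^4\bigl(1-O(\delta+\sqrt\eta+M^{-1}\delta^{-2})-o(1)\bigr)
$$
points are reached. It remains to choose $\delta$ small, then $M$ large, then $\eta$ small.
\end{proof}

\section{Jacobians in isogeny classes of split abelian fourfolds}
To pass from points to isogeny classes we need most classes to be large. If $|a|<2\sqrt q$ and $p\nmid a$, the elliptic curves over $\fq$ of trace $a$ whose endomorphism ring is generated by Frobenius are counted by the class number $h(a^2-4q)$ \cite{wa}.

\begin{lem}\label{class}
For every $\eps>0$ there is $\delta>0$ such that, for large $p$, all but at most $\eps\sqrt q$ integers $|a|\le2\sqrt q$ satisfy $p\nmid a$ and $h(a^2-4q)\ge\delta\sqrt q$.
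\end{lem}

\begin{proof}
Discard the multiples of $p$ and the integers with $|a|>(2-\eps/10)\sqrt q$. For $\Delta=a^2-4q$ we have $h(\Delta)=\sqrt{|\Delta|}\,L(1,\chi_\Delta)/\pi$.

By \cite[Proposition 2.2]{gs}, for all but $Q^{1/5+o(1)}$ primitive characters of conductor at most $Q$, the value $L(1,\chi)$ is asymptotic to its Euler product over the primes $r\le(\log Q)^{10}$. Take $Q=4q$. An imaginary quadratic field contains $O(\log q)$ integers of norm $q$, so the exceptional characters account for $o(\sqrt q)$ values of $a$. The primes above $(\log Q)^{10}$ that divide $\Delta$ contribute a factor $1+o(1)$. For the remaining $a$, therefore,
$$
\log L(1,\chi_\Delta)=\sum_{r\le(\log Q)^{10},\ r\nmid2p}\frac1r\Bigl(\frac{a^2-4q}r\Bigr)+O(1).
$$
Each Legendre symbol has sum $-1$ as $a$ runs modulo $r$. For $r\ne r'$, the mean over $|a|\le2\sqrt q$ of the product of the two symbols is thus $1/(rr')+O(rr'/\sqrt q)$. So the sum over $r$ has bounded mean square, and Chebyshev's inequality ends the proof.
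\end{proof}

\begin{teor}\label{main}
For every $\eps>0$ there are $p_0$ and $c_0>0$ with the following property. Let $\fq$ have characteristic at least $p_0$. For all but at most $\eps q^2$ quadruples of integers $(a_1,\dots,a_4)$ with $|a_i|\le2\sqrt q$, there are at least $c_0q$ non-isomorphic smooth projective curves of genus $4$ over $\fq$ with zeta function
$$
\frac{\prod_{i=1}^4(1-a_iT+qT^2)}{(1-T)(1-qT)} .
$$
\end{teor}

\begin{proof}
Two of the four integers have the same parity. As the statement is symmetric, we may assume $a_3\equiv a_4\pmod2$, at the cost of a constant factor in $\eps$.

Choose finite sets $\mathcal D_1,\mathcal D_2$ of odd primes such that Lemma \ref{planes} applies to all pairs in $\mathcal D_1\times\mathcal D_2$, and
$$
\prod_{d\in\mathcal D_i}\Bigl(1-\frac{d-2}{d^2}\Bigr)<\eps\qquad(i=1,2).
$$
This is possible because the sum of the reciprocals of the primes diverges. By the Chinese remainder theorem, for all but $O(\eps q^2)$ quadruples there are $d_1\in\mathcal D_1$ and $d_2\in\mathcal D_2$ with
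$$
a_i\equiv a_4\pmod{d_i},\qquad d_i\nmid a_4^2-4q\qquad(i=1,2).
$$
Discarding $O(\eps q^2)$ more, we may assume that each $a_i$ satisfies the conclusion of Lemma \ref{class}. These implied constants are absolute.

Fix such a quadruple and its primes, and let $N=2d_1d_2$. For each $i$ consider the $h(a_i^2-4q)\ge\delta\sqrt q$ curves described before Lemma \ref{class}. Frobenius is not a scalar on their $d$-torsion, for any prime $d\mid N$. By the pigeonhole principle, some $Y_{\gamma_4}(\fq)$ contains at least $\delta N^{-4}\sqrt q$ of the curves with trace $a_4$.

Let $i\le3$, and take one of the curves with trace $a_i$. Its Frobenius matrix modulo $d_i$ is conjugate to $\mu_i^{-1}\gamma_4\mu_i$, since both are non-scalar and have the same characteristic polynomial. The conjugating matrix can be taken in $\SL_2(\F_{d_i})$. This is clear for $d_3=2$. For $i=1,2$ the characteristic polynomial is separable, so the determinant is surjective on the centralizer. Lift this matrix to $\SL_2(\Z/N)$ and apply the pigeonhole principle again. We obtain an admissible $(\gamma_1,\dots,\gamma_4)$ such that each $Y_{\gamma_i}(\fq)$ has at least $\delta N^{-4}\sqrt q$ points of trace $a_i$.

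Let $\mathcal C$ be the set of points of $\prod Y_{\gamma_i}(\fq)$ with traces $a_1,\dots,a_4$. Then $|\mathcal C|\ge\delta^4N^{-16}q^2$, and for fixed data $(d_1,d_2,\gamma_1,\dots,\gamma_4)$ the sets attached to distinct quadruples are disjoint. Apply Proposition \ref{reach} with a parameter $\eps'$. For each choice of data, at most $2\eps'\delta^{-4}N^{16}q^2$ quadruples have fewer than half of their points reached. The number of choices is bounded independently of $q$ and $\eps'$. So for small $\eps'$ these quadruples number at most $\eps q^2$ in all.

For each remaining quadruple, at least $\frac12\delta^2N^{-8}q$ values of $y$ occur in reached points $(x,y)\in\mathcal C$. A point $y'$ is joined to at most $\sum_{\ell\in L}(\ell+1)^2$ points $y$. Hence $D(\fq)$ has $\gg_\eps q$ points with traces $a_1,\dots,a_4$. They give curves with the required zeta function, and the fibres of $D\to\mathcal M_4$ are bounded by Proposition \ref{D}. Rescaling $\eps$ finishes the proof.
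\end{proof}

Some exceptions are unavoidable. For ordinary traces $(a,a,a,a+1)$, Serre's resultant criterion shows that every principal polarization in the class is decomposable (see \cite{hnr}), so the class contains no jacobian.

\begin{thebibliography}{99}
\bibitem{ba} W. Barth, Abelian surfaces with $(1,2)$-polarization, Adv. Stud. Pure Math. 10 (1987), 41--84.
\bibitem{bk} N. Bruin, A. Kulkarni, On $(2,2)$-decomposable genus 4 Jacobians, arXiv:2309.01959.
\bibitem{co} C.-L. Chai, F. Oort, Abelian varieties isogenous to a Jacobian, Ann. of Math. 176 (2012), 589--635.
\bibitem{cou} L. Clozel, H. Oh, E. Ullmo, Hecke operators and equidistribution of Hecke points, Invent. Math. 144 (2001), 327--351.
\bibitem{de} P. Deligne, La conjecture de Weil II, Publ. Math. IH\'ES 52 (1980), 137--252.
\bibitem{gs} A. Granville, K. Soundararajan, The distribution of values of $L(1,\chi_d)$, Geom. Funct. Anal. 13 (2003), 992--1028.
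\bibitem{ho} E. W. Howe, Quickly constructing curves of genus 4 with many points, arXiv:1506.04478.
\bibitem{hnr} E. W. Howe, E. Nart, C. Ritzenthaler, Jacobians in isogeny classes of abelian surfaces over finite fields, Ann. Inst. Fourier 59 (2009), 239--289.
\bibitem{ik} A. Ikeda, Bielliptic curves of genus three and the Torelli problem for certain elliptic surfaces, arXiv:1701.06984.
\bibitem{knrr} M. Kirschmer, F. Narbonne, C. Ritzenthaler, D. Robert, Spanning the isogeny class of a power of an elliptic curve, arXiv:2004.08315.
\bibitem{mn} D. Maisner, E. Nart, Zeta functions of supersingular curves of genus 2, Canad. J. Math. 59 (2007), 372--392.
\bibitem{mar} V. O. Marcucci, J. C. Naranjo, Prym varieties of double coverings of elliptic curves, arXiv:1111.3340.
\bibitem{nr} E. Nart, C. Ritzenthaler, Jacobians in isogeny classes of supersingular abelian threefolds in characteristic 2, Finite Fields Appl. 14 (2008), 676--702.
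\bibitem{se1} J.-P. Serre, {\it Trees}, Springer, 1980.
\bibitem{se2} J.-P. Serre, Le probl\`eme des groupes de congruence pour $\SL_2$, Ann. of Math. 92 (1970), 489--527.
\bibitem{st} A. N. Shankar, J. Tsimerman, Unlikely intersections in finite characteristic, Forum Math. Sigma 6 (2018), arXiv:1610.03552.
\bibitem{th} J. G. Thompson, Hecke operators and noncongruence subgroups (with a letter from J.-P. Serre), in {\it Group theory (Singapore, 1987)}, de Gruyter, 1989.
\bibitem{ts} J. Tsimerman, The existence of an abelian variety over $\overline\Q$ isogenous to no Jacobian, Ann. of Math. 176 (2012), 637--650.
\bibitem{ve} J.-L. Verdier, Stratifications de Whitney et th\'eor\`eme de Bertini--Sard, Invent. Math. 36 (1976), 295--312.
\bibitem{wa} W. C. Waterhouse, Abelian varieties over finite fields, Ann. Sci. \'Ecole Norm. Sup. (4) 2 (1969), 521--560.
\bibitem{xu} J. Xu, Stratification for multiplicative character sums, arXiv:1709.01663.
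\end{thebibliography}

\end{document}
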